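\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathptmx}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{\indent \sc Theorem}[section]
\newtheorem{prop}[thm]{\indent \sc Proposition}
\newtheorem{cor}[thm]{\indent \sc Corollary}
\newtheorem{lem}[thm]{\indent \sc Lemma}
\newtheorem{defi}[thm]{\indent \sc Definition}

\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\HO}{\operatorname{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\RZ}{\operatorname{RZ}}

\begin{document}
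\title{The Gersten-type conjecture for semistable families and motivic cohomology of regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a regular local ring essentially of finite type over a discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field. We prove that the integral motivic cohomology of $R$ vanishes above the weight, with no hypothesis on ramification. We deduce the Gersten-type conjecture for the mod $p$ \'{e}tale motivic cohomology over the Zariski local rings of all strictly semistable families. For odd $p$ we also deduce Gersten's conjecture for mod $p$ $K$-theory when the reduced closed fiber has strict normal crossings. Resolution of singularities is not used.
\end{abstract}

\section{Introduction}

Let $\Lambda$ be a discrete valuation ring of mixed characteristic $(0,p)$ with prime element $\pi$ and perfect residue field $\kappa$. Let $\Z(n)$ be Bloch's cycle complex and $\Z(n)_{\et}$ its \'{e}tale sheafification. For a regular local ring $R$ essentially of finite type over $\Lambda$, the filtration by codimension gives a complex
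\begin{align}\label{Cous}
0\to \HO^{q}_{\et}(R,\Z/p(n))&\to\bigoplus_{x\in\spec(R)^{(0)}}\HO^{q}_{x}(R_{\et},\Z/p(n))\nonumber\\
&\to\bigoplus_{x\in\spec(R)^{(1)}}\HO^{q+1}_{x}(R_{\et},\Z/p(n))\to\cdots.
\end{align}
Following Sakagaito, we refer to its exactness as the Gersten-type conjecture. By \cite[Proposition 1.6]{Sak3}, it is closely tied to the vanishing
\begin{equation}\label{Van}
\HO^{i}_{\Zar}(R,\Z(n))=0\qquad(i>n).
\end{equation}
The following cases were known.

\begin{thm}
\begin{itemize}
\item[(a)] (Geisser \cite[Corollary 4.4]{Ge}, after Gillet--Levine \cite{GiL}) If $R$ is essentially smooth over $\Lambda$, then (\ref{Van}) holds.
\item[(b)] (Sakagaito \cite{Sak1}, \cite{Sak2}) If moreover $\mu_p\subset\Lambda$, then (\ref{Cous}) is exact for all $q$ and $n$.
\item[(c)] (L\"uders \cite{Lu}) The Gersten conjecture for $p$-adic \'{e}tale Tate twists holds Nisnevich locally on smooth $\Lambda$-schemes.
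\item[(d)] (Sakagaito \cite[Corollary 1.7]{Sak3}) If $\mu_p\subset\Lambda$, then (\ref{Cous}) is exact for two-dimensional henselian local rings of strictly semistable families.
\end{itemize}
\end{thm}

For general $R$ the method of Quillen and Gillet--Levine is not available, and Gersten's conjecture for $K$-theory is false, both mod $p$ (Feld \cite{Fe}) and integrally (\cite{OA}). The case $i=2n$ of (\ref{Van}) is the question of Claborn and Fossum on the Chow groups of $R$. Chen and Ding \cite{CD} recently settled that case assuming the resolution of singularities announced in December 2026. Our first objective is to prove (\ref{Van}) in all degrees, without that assumption.

\begin{thm}[Theorem \ref{main}]\label{IntV}
Let $R$ be a regular local ring essentially of finite type over $\Lambda$. Then $\HO^{i}_{\Zar}(R,\Z(n))=0$ for all $i>n$.
\end{thm}

Taking $\Lambda=\Z_{(p)}$, this covers the local rings of all regular schemes of finite type over $\Z$.

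\begin{cor}[Corollary \ref{BL}]\label{IntBL}
Let $X$ be a regular scheme of finite type over $\Lambda$.
\begin{itemize}
\item[(a)] (Beilinson--Lichtenbaum conjecture) $\Z(n)\simeq\tau_{\leq n+1}R\epsilon_{*}\Z(n)_{\et}$ on $X_{\Zar}$.
\item[(b)] (Sato's conjecture \cite[Conjecture 1.4.1 (1)]{SaP}) If $X$ is a semistable family, then $\Z/p^{r}(n)_{\et}$ is the $p$-adic \'{e}tale Tate twist $\fT_{r}(n)$.
\item[(c)] For every local ring $R$ of $X$, the generalized Brauer group $\HO^{n+1}_{\et}(R,\Z/p^{r}(n))$ injects into $\HO^{n+1}_{\et}(k(R),\Z/p^{r}(n))$.
\end{itemize}
\end{cor}

Our second objective is the Gersten-type conjecture itself.

\begin{thm}[Theorems \ref{SNC} and \ref{GT}]\label{IntG}
Let $R$ be as in Theorem \ref{IntV}. Suppose that $\pi=ut_{1}^{e_{1}}\cdots t_{r}^{e_{r}}$, where $u$ is a unit, $e_i>0$, and $t_{1},\dots,t_{r}$ are part of a regular system of parameters.
\begin{itemize}
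\item[(a)] The Gersten complexes for $\HO^{q}_{\et}(R[1/p],\mu_{p}^{\otimes n})$ and $\HO^{q}_{\Zar}(R,\Z/p(n))$ are exact. So is the Gersten complex for $K_{q}(R;\Z/p)$ if $p$ is odd.
\item[(b)] If the $e_{i}$ are prime to $p$, then (\ref{Cous}) is exact for all $q$ and all $n\geq0$. In particular this holds for every local ring of a strictly semistable family.
\end{itemize}
\end{thm}

No roots of unity are required, $R$ is not henselized, and its dimension and the number $r$ of branches are arbitrary.

To prove Theorem \ref{IntV} we write $R=A/(f)$ with $A$ essentially smooth, and we show that a class $\alpha$ on $A[1/f]$ of degree greater than its weight is zero. In \S\ref{SQ} we prove a substitute for resolution of singularities: every projective integral flat $\Lambda$-scheme has a modification by a quasi-smooth derived scheme (Theorem \ref{QS}). The proof uses the key polynomials of MacLane \cite{ML} in the form of \cite{APZ}. In \S\ref{SM} we show that a class which is pulled back from a smooth $\Lambda$-scheme to a quasi-smooth projective $A$-scheme has zero push-forward above the weight (Proposition \ref{KV}). The induction on the dimension of the closed fiber is that of \cite[Theorem 3.1]{CD}, where fundamental classes are treated; a related use of blow-ups appears in \cite{KV}. In \S\ref{SL} we show that, if $\alpha$ lifts to algebraic cobordism, then it comes from a smooth $\Lambda$-scheme after $\PP^{1}$-suspension and a blow-up (Theorem \ref{lift}). This is the main new step, and it is what gives access to the degrees $i<2n$. The three results are combined in \S\ref{SV}, and Theorem \ref{IntG} is deduced in \S\ref{SG}.

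Among recent results, we use the integral Hopkins--Morel theorem of Bachmann--Hopkins and a convergence theorem of Chen (Theorem \ref{HM}). We do not treat imperfect $\kappa$, nor (\ref{Cous}) when $p$ divides some $e_{i}$. Gersten's conjecture with integral coefficients for discrete valuation rings is not affected by our results.

\subsection*{Notations}
We write $X^{(c)}$ for the set of points of codimension $c$, $\kappa(x)$ for a residue field, $k(X)$ for a function field, and $\epsilon:X_{\et}\to X_{\Zar}$ for the change of sites. SNC stands for strict normal crossing. Valuations are written additively. Unlabelled products are taken over $\Lambda$. A class of degree $i$ and weight $n$ is said to have \emph{excess} $i-n$.

In \S\S\ref{SM}--\ref{SV}, $A$ is the semilocal ring of a connected smooth affine $\Lambda$-scheme at finitely many closed points of its closed fiber, $f\in A$ is a nonzero element with $A/(f)$ regular, $\fX=\spec(A)$ and $U=\spec(A[1/f])$.

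\section{Preliminary}

\subsection{Motivic cohomology}
For a noetherian scheme $Z$ of finite dimension, let $R\Gamma(Z,n)$ be the $\A^{1}$-invariant motivic cohomology of weight $n$, represented by the spectrum $H\Z$ of \cite{BEM}, and let $\HO^{i,n}(Z)$ be its cohomology. It vanishes for $n<0$. If $Z$ is essentially smooth over $\Lambda$, then $\HO^{i,n}(Z)=\HO^{i}_{\Zar}(Z,\Z(n))$ (\cite{Sp}, \cite{BEM}). Bloch's groups have localization sequences, flat pull-backs and proper push-forwards (\cite{Le}, \cite{Ge}). In the coniveau spectral sequence a point $z$ of codimension $c$ contributes $\HO^{i-2c,n-c}(\kappa(z))$, which is zero for $i-n>c$ and is $K^{M}_{n-c}(\kappa(z))$ for $i-n=c$.

\begin{thm}[{\cite[Theorems 7.2, 7.3]{BH}, \cite[Theorem 1.5]{Ch}; see \cite[\S2.1]{CD}}]\label{HM}
Over a noetherian scheme of finite dimension, the slices of $\MGL$ are $s_{q}\MGL\simeq H\Z(q)[2q]\otimes L_{q}$, where $L_{*}$ is the Lazard ring. For fixed $a,b$, the effective covers satisfy $\pi_{a,b}(f_{q}\MGL)=0$ for $q\gg0$.
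\end{thm}

\begin{cor}\label{top}
If $Z$ has no nonzero motivic cohomology class of excess $>\varepsilon$, then every class of excess $\varepsilon$ comes from $\MGL$.
\end{cor}
\begin{proof}
The obstruction to lifting a class of $\HO^{i,n}(Z)$ lies in $(f_{1}\MGL)^{i+1,n}(Z)$. This group has a finite filtration by subquotients of $\HO^{i+1+2q,n+q}(Z)\otimes L_{q}$, $q\geq1$.
\end{proof}

\subsection{Quasi-smooth morphisms}
A morphism of derived schemes is quasi-smooth if it is locally the derived zero locus of finitely many functions on a smooth scheme. A proper quasi-smooth morphism $g$ of virtual relative dimension $d$ has a push-forward $g_{*}$ of bidegree $(-2d,-d)$ on $\HO^{*,*}$. It is compatible with composition and derived base change, and it satisfies the projection formula (\cite{DJK}, \cite{Kh}).

A quasi-smooth closed immersion $W\to Q$ of virtual codimension $c$ has a derived blow-up, which is proper and quasi-smooth of virtual relative dimension $0$ over $Q$, and whose exceptional divisor is a $\PP^{c-1}$-bundle over $W$ \cite{KR}. The blow-up is functorial for commutative squares which are cartesian on classical truncations and surjective on conormal sheaves. Under the resulting map, the exceptional divisor pulls back to the exceptional divisor.

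\begin{lem}\label{reg}
Let $W\to Q$ be a morphism of derived schemes essentially of finite type over $\Lambda$. If $W$ is essentially quasi-smooth over $\Lambda$ and $Q$ is regular, then the cotangent complex $L_{W/Q}$ has Tor-amplitude $\leq1$.
\end{lem}
\begin{proof}
The amplitude is $\leq2$. Let $K$ be a residue field of $W$. Then $H_{2}(L_{W/Q}\otimes K)$ is the kernel of the first of the maps
\[
H_{1}(L_{Q/\Lambda}\otimes K)\to H_{1}(L_{W/\Lambda}\otimes K)\to H_{1}(L_{K/\Lambda}).
\]
The composite is injective, because $H_{2}(L_{K/Q})=0$ for regular $Q$.
\end{proof}

\subsection{$p$-adic vanishing cycles}\label{VC}
Let $X$ be a strictly semistable family over $\Lambda$, with closed fiber $\iota:Y\to X$ and generic fiber $j:X[1/p]\to X$. Put $M^{q}=\iota^{*}R^{q}j_{*}\mu_{p}^{\otimes q}$. Let $\lambda^{q}_{Y}$ and $\nu^{q}_{Y}$ be Sato's mod $p$ logarithmic Hodge--Witt sheaves \cite{SaL}; both equal $\Omega^{q}_{Y,\log}$ if $Y$ is smooth. Let $\omega^{\bullet}_{Y}$ be the logarithmic de Rham complex, with cycles $\mathcal{Z}^{a}$ and boundaries $\mathcal{B}^{a}$. We use the following results of Bloch--Kato, Hyodo and Sato (\cite{BK}, \cite{Hy}, \cite[\S\S3.3, 3.4, 4.2]{SaP}), for $q\geq1$.
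\begin{itemize}
\item[(V1)] There are subsheaves $U^{1}M^{q}\subset FM^{q}\subset M^{q}$ with $M^{q}/FM^{q}\simeq\nu_{Y}^{q-1}$ by the residue map, and $FM^{q}/U^{1}M^{q}\simeq\lambda^{q}_{Y}$ by $d\log$.
\item[(V2)] $U^{1}M^{q}$ has a finite filtration with graded pieces of the form $\omega_{Y}^{a}/\mathcal{B}^{a}$ or $\omega_{Y}^{a}/\mathcal{Z}^{a}$. A form $x\,d\log y_{1}\wedge\dots\wedge d\log y_{a}$ corresponds to a symbol $\{1+\pi^{l}x,y_{1},\dots,y_{a}\}$ or $\{1+\pi^{l}x,y_{1},\dots,y_{a},\pi\}$.
\item[(V3)] $M^{q}/U^{1}M^{q}$ is an extension of $\omega^{q}_{Y,\log}$ by $\omega^{q-1}_{Y,\log}$, compatibly with symbols. The sheaf $\omega^{a}_{Y,\log}$ is the kernel of the surjection $1-C^{-1}:\omega_{Y}^{a}\to\omega_{Y}^{a}/\mathcal{B}^{a}$, and $C^{-1}$ identifies $\omega^{a}_{Y}$ with $\mathcal{Z}^{a}/\mathcal{B}^{a}$.
\item[(V4)] $\fT_{1}(n)$ is the fiber of the residue map $\tau_{\leq n}Rj_{*}\mu_{p}^{\otimes n}\to\iota_{*}\nu_{Y}^{n-1}[-n]$. It lies in degrees $\leq n$.
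\end{itemize}

\section{Quasi-smooth modifications}\label{SQ}

\begin{thm}\label{QS}
Let $Z$ be an integral scheme, projective and flat over $\Lambda$. There are a derived scheme $W$, projective and quasi-smooth over $\Lambda$, and a morphism $W\to Z$ which is an isomorphism over a dense open subset.
\end{thm}

Let $O$ be a local domain essentially of finite type over $k(\Lambda)$. Let $M\subset O^{\times}$ be a subgroup containing $k(\Lambda)^{\times}$ such that $O$ is a localization of the subring $\Lambda[M]$. We call the elements of $M$ \emph{monomials}. An \emph{$M$-model} is the closure $Z\subset\PP^{s}_{\Lambda}$ of a point with coordinates in $M$, such that $O$ is the local ring of $Z$ at the corresponding point $\xi$.

The $M$-models form a directed system. On a large model, any given finite set of monomials generates an invertible fractional ideal, and any given monomial $\mu$ defines a morphism to $\PP^{1}$. In the latter case, $\mu$ is regular at the center of every valuation $w$ with $w(\mu)\geq0$. We say that $(O,M)$ is \emph{covered} if every $M$-model receives a morphism from a projective quasi-smooth derived $\Lambda$-scheme which is an isomorphism over a neighborhood of $\xi$. It suffices to check this on a cofinal family of models.

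\begin{lem}\label{line}
Let $(O,M)$ be covered, and let $\mathcal{R}\subset M\cup\{0\}$ be an additive group containing $1$. Let $O'$ be the localization of $O[\Phi]$ at a prime which lies over the maximal ideal of $O$ and contains no $\Phi+r$ with $r\in\mathcal{R}$. Let $N$ be the group generated by $M$ and these $\Phi+r$. Then $(O',N)$ is covered.
\end{lem}
\begin{proof}
The coordinates of a given $N$-model are Laurent monomials in elements $c_{1},\dots,c_{a}\in M$ and $\Phi+r_{1},\dots,\Phi+r_{s}$. We may assume that the $r_{j}$ are distinct, $r_{1}=0$ and $r_{2}=-1$. Consider the universal curve
\[
\overline{M}_{0,s+2}\times(\PP^{1})^{a}\to\overline{M}_{0,s+1}\times(\PP^{1})^{a}
\]
with marked points $-r_{1},\dots,-r_{s},\infty$. It is toroidal, and the universal functions $c_{i}$, $r_{i}-r_{j}$, $\Phi+r_{j}$ are units away from the boundary.

Subdivide the cone complex of the source so that the given coordinates define a morphism to projective space. By the combinatorial statement \cite[Proposition 4.4]{AK}, further projective subdivisions give an equidimensional morphism $C\to B$ with $B$ smooth over $\Lambda$. It is flat since $C$ is Cohen--Macaulay. Let $C'\to C$ be a projective toroidal resolution. Over the interior of $B$, both $C'$ and $C$ are the original $\PP^{1}$-bundle.

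Cross-ratios embed $\overline{M}_{0,s+1}$ into a product of projective lines. So $B$ is covered by affine opens whose rings are generated by Laurent monomials in the $c_{i}$ and $r_{i}-r_{j}$. Hence our $O$-point of the interior of $B$ extends to a morphism $Z\to B$ from an $M$-model. The scheme $Z\times_{B}C$ is flat over $Z$ with generic fiber $\PP^{1}$. It is therefore integral, and it maps to the given $N$-model. If $W\to Z$ is as in the definition, the derived fiber product $W\times_{B}C'$ has the required properties, because $C'\to B$ is a morphism of smooth $\Lambda$-schemes.
\end{proof}

Let $D$ be a polynomial ring over a field $L$, and let $M$ be generated by $L^{\times}$ and some nonzero elements of $D$. Consider the condition
\begin{itemize}
\item[$(*)$] For every valuation $w$ of $k(D)$ and every finite subset of $M$, there is a valuation $w'$ of $k(D)$ which agrees with $w$ on this subset, such that each nonzero $x\in D$ is a sum of monomials whose least $w$-value is $w'(x)$.
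\end{itemize}
Let $M_{k}\subset L(t)^{\times}$ be generated by the nonzero polynomials of degree $\leq k$. Let $N_{k}\subset L(t,\Phi)^{\times}$ be generated by $M_{k-1}$ and the $\Phi+r$ with $r\in L[t]$, $\deg r<k$.

\begin{lem}\label{key}
The pairs $(L[t],M_{k})$ for $k\geq1$ and $(L[t,\Phi],N_{k})$ for $k\geq2$ satisfy $(*)$.
\end{lem}
\begin{proof}
For the first pair, extend $w$ to $\bar{L}(t)$. Given finitely many polynomials of degree $\leq k$, among them $t$, let $\delta_{0}$ be the largest value of $w(t-b)$ at their roots $b$. Choose $a\in\bar{L}$ of least degree over $L$ with $w(t-a)\geq\delta_{0}$. Replace it by a conjugate for which $\delta=w(t-a)$ is largest. Its minimal polynomial $\phi$ has degree $\leq k$. Put
\[
w'\Bigl(\sum c_{j}(t-a)^{j}\Bigr)=\min_{j}\,(w(c_{j})+j\delta).
\]
Then $w'(t-b)=\min(\delta,w(t-b))$ for $b\in\bar{L}$. So $w'=w$ on the given polynomials, on $\phi$, and on all polynomials in $L[t]$ of degree $<\deg\phi$.

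Write $x=\sum x_{j}\phi^{j}$ with $\deg x_{j}<\deg\phi$. The graded ring of $w'$ on $\bar L[t]$ is a polynomial ring in the initial form of $t-a$. In this variable, the initial form of $\phi$ has positive degree. That of $x_{j}$ has degree $0$, since its roots $b$ satisfy $w(t-b)<\delta$. So the terms cannot cancel, and $w'(x)=\min w(x_{j}\phi^{j})$. The nonzero terms lie in $M_{k}$.

For the second pair, choose among the finitely many given $\Phi+r_{j}$ one, $\Phi+r$, of largest $w$-value. Take $w'$ on $L(t)$ as above, equal to $w$ on the given elements of $M_{k-1}$ and on the nonzero $r_{j}-r$. Extend it by $w'(\sum x_{l}(\Phi+r)^{l})=\min_l(w'(x_{l})+l\,w(\Phi+r))$. Then $w'(\Phi+r_{j})=w(\Phi+r_{j})$ for all $j$.
\end{proof}

\begin{lem}\label{div}
Let $O$ be a local ring of $D$. Suppose that $(O,M)$ is covered and that $(D,M)$ satisfies $(*)$. Let $h\in D$ be irreducible and a nonunit of $O$. Then $O/(h)$, with the image of $M$, is covered.
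\end{lem}
\begin{proof}
Let $Z$ be an $M$-model and $Z_{1}\subset Z$ the closure of $\spec O/(h)$. It suffices to find a larger model $Z'$ and an effective Cartier divisor on $Z'$ which maps into $Z_{1}$ and is defined by $h$ near $\xi$. Indeed, we can then take its derived pull-back to a quasi-smooth $W\to Z'$.

Let $w$ be a valuation of $k(D)$ with center on $Z$. The center lies in an affine chart generated by monomials of value $\geq0$. Let $x_{1},\dots,x_{s}$ generate the ideal of $Z_{1}$ in this chart. Each $x_{i}$ is a sum of monomials of value $\geq0$, and $x_{i}/h$ is the quotient of an element of $D$ by a monomial. Apply $(*)$ to all these monomials. We obtain $w'(x_{i})\geq0$ and an expression $h=\sum_{l}\mu_{l}$ with $w(\mu_{l})\geq w(\mu_{0})=w'(h)$. Moreover $x_{i}/h$ is a sum of monomials of value $\geq-w(\mu_{0})$. Thus
\begin{equation}\label{gauss}
x_{i}=(h/\mu_{0})\cdot(\text{a sum of monomials of value}\geq0).
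\end{equation}

Only finitely many inequalities have been used, so they hold in a neighborhood of $w$. Finitely many such neighborhoods, indexed by $j$, cover the Riemann--Zariski space of $Z$. Choose $Z'$ such that all monomials which occur define morphisms to $\PP^{1}$, the fractional ideals $(\mu_{j,l})_{l}=\OO(-E_{j})$ are invertible, and the Cartier divisors $E_{j}$ are locally totally ordered. Put $E=\max_{j}E_{j}$. Since $h$ is a section of each $\OO(-E_{j})$, the divisor $\operatorname{div}(h)-E$ is effective.

Every point of $Z'$ is the center of a valuation in some neighborhood $j$. Near that point, the equation of $\operatorname{div}(h)-E$ divides $h/\mu_{j,0}$, and hence divides the $x_{i}$ by (\ref{gauss}). So the divisor maps into $Z_{1}$. Finally $E$ is trivial near $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{QS}]
We must show that $(L,L^{\times})$ is covered for each finitely generated extension $L$ of $k(\Lambda)$. This is clear for $L=k(\Lambda)$, so it suffices to pass from $L$ to a simple extension $L_{1}$. If $L_{1}=L(t)$ is transcendental, put $O=L(t)$ and $n=\infty$. If $L_{1}=L[t]/(g)$ with $n=\deg g\geq2$, put $O=L[t]_{(g)}$.

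We claim that $(O,M_{k})$ is covered for $1\leq k<n$. For $k=1$ this is Lemma \ref{line}. If it holds for $k-1$, Lemma \ref{line} applies to $N_{k}$ and the point $\Phi=t^{k}$ over the closed point of $O$. Lemmas \ref{key} and \ref{div} with $h=\Phi-t^{k}$ then give the claim for $k$.

In the transcendental case, every projective model of $L_{1}$ is an $M_{k}$-model for some $k$. In the algebraic case, $M_{n-1}$ maps onto $L_{1}^{\times}$, and we apply Lemma \ref{div} with $h=g$.
\end{proof}

\section{Two moving lemmas}\label{SM}

In this section $\kappa$ is infinite. A closed subset of a smooth $\Lambda$-scheme is \emph{$c$-thin} if it has codimension $\geq c$ in both fibers.

\begin{lem}\label{thin}
Let $P$ be smooth and quasi-projective over $\Lambda$, and let $\beta$ be a class with support in $Z\subset P$, of excess $\geq c\geq1$. After enlarging $Z$, the class $\beta$ comes from a $c$-thin subset. If $S\subset P_{\kappa}$ is closed, $\dim S\leq c-2$, $P$ is projective and $Z\cap S=\emptyset$, then the enlarged $Z$ can be taken disjoint from $S$.
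\end{lem}
\begin{proof}
By the coniveau spectral sequence, $\beta$ comes from a subset of $Z$ of codimension $\geq c$ in $P$. Let $z\in P_{\kappa}$ be a generic point of this subset, of codimension $c$. The value of $\beta$ at $z$ lies in Milnor $K$-theory.

Take $c-1$ general hypersurfaces of large degree containing $z$, and let $Z'$ be the component of their intersection through $z$. Then $\OO_{Z',z}$ is a discrete valuation ring with prime element $\pi$. In the last situation of the statement, $Z'\cap S=\emptyset$. By approximation on the normalization of $Z'$, there is a sum of symbols on $k(Z')$ whose residue at $z$ is the value of $\beta$, and whose residues at the other generic points of $Z'_{\kappa}$ vanish. Subtract its boundary from $\beta$, and do this for each $z$.
\end{proof}

The next statement is a form of Chow's moving lemma, proved by the classical method of projecting cones.

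\begin{prop}\label{chow}
Let $P$ be smooth and quasi-projective over $\Lambda$, $\Delta\subset P$ a relative SNC divisor, and $S\subset P_{\kappa}$ a projective subscheme of dimension $\leq b$. Every class $\beta$ on $P\setminus\Delta$ of excess $>b$ vanishes on $P'\setminus\Delta$ for some open neighborhood $P'$ of $S$.
\end{prop}
\begin{proof}
By the Gysin sequence and induction on the number of components, we may assume $\Delta=\emptyset$.

\emph{Step 1: $P$ is open in $\PP^{r}$.} We claim that a class on $\PP^{r}$ of excess $\geq b+2$, with support $Z$ disjoint from $S$, comes from a linear subspace of codimension $b+1$ disjoint from $S$, after enlarging $Z$ away from $S$. We use induction on $b$. The case $b=-1$, where $S$ is empty, is trivial.

By Lemma \ref{thin} we may assume that $Z$ is $(b+2)$-thin. The join of $Z_{\kappa}$ and $S$ has dimension $<r$. So the cone $C$ over $Z$ with a general vertex $o\in\PP^{r}(\Lambda)$ is disjoint from $S$. Let $H$ be a general hyperplane. The blow-up of $o$ is a $\PP^{1}$-bundle over $H$, and our class restricts to zero on the exceptional section. By the projective bundle formula with supports, the class with support in $C$ is the push-forward of a class on $H$ with support in $C\cap H$. The latter has excess $\geq b+1$, and $\dim(S\cap H)\leq b-1$. The claim follows.

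Apply the claim to the boundary of $\beta$. The cohomology with support in a linear subspace injects into that of $\PP^{r}$. So, after shrinking $P$, the boundary vanishes and $\beta$ extends to $\PP^{r}$. There are no classes of positive excess on $\spec\Lambda$, by Lemma \ref{thin}. Hence $\beta$ is divisible by the $(b+1)$-st power of the hyperplane class, and it vanishes near $S$.

\emph{Step 2: the general case.} Let $P$ have relative dimension $r$ and projective closure $\bar{P}$. The class $\beta$ comes from a class $\beta_{Z}$ with $(b+1)$-thin support $Z$. We use induction on $\dim(Z\cap S)$; there is nothing to prove if $Z\cap S=\emptyset$.

Let $\rho:\bar{P}\to\PP^{r}$ be a general linear projection. It is finite, flat on $P$, and \'{e}tale at the generic points of $Z\cap S$. It does not identify a geometric point of $\bar{Z}_{\kappa}$ with a different point of $S$, since their join has dimension $\leq r$. So $P_{0}=\PP^{r}\setminus\rho(\bar{Z}\setminus Z)$ contains $\rho(S)$. Replace $P$ by $P\cap\rho^{-1}(P_{0})$. Then $Z$ is finite over $P_{0}$, and $\rho^{*}\rho_{*}\beta_{Z}$ vanishes near $S$, after forgetting supports, by Step 1.

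The class $\beta_{Z}-\rho^{*}\rho_{*}\beta_{Z}$ has the $(b+1)$-thin support $\rho^{-1}\rho(Z)$, which meets $S$ in $Z\cap S$. It is zero on the open subset of $P$ over which $P\times_{P_{0}}Z$ consists of the diagonal. This open set contains all points of $S$ at which $\rho$ is \'{e}tale. So the class has a $(b+1)$-thin support which meets $S$ in smaller dimension, and the induction applies.
\end{proof}

By a \emph{base} we mean a connected smooth $\Lambda$-scheme $B$ with a projective morphism $f:B\to\A^{1}$ which is smooth and surjective over $\mathbb{G}_{m}$, such that $f=0$ is supported on a relative SNC divisor. We regard $\fX$ as an $\A^{1}$-scheme by $f\in A$. Then $\fX\times_{\A^{1}}B$ is flat over $\fX$. It is also regular: if $x$ is a local equation of a component of the divisor, then $x$ cuts out in $\fX\times_{\A^{1}}B$ a Cartier divisor which is smooth over the regular ring $A/(f)$.

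\begin{prop}\label{KV}
Let $P$ be smooth and quasi-projective over a base $B$. Let $g:W\to\fX$ be projective and quasi-smooth of virtual relative dimension $d$, and let $\varphi:W\to P$ be a morphism over $\A^{1}$. If a class $\beta$ on $P[1/f]$ has excess $>d$, then $g_{*}\varphi^{*}\beta=0$ on $U$.
\end{prop}
\begin{proof}
Let $b(W)$ be the largest dimension of a fiber of $g$ over a closed point. Suppose $b(W)\leq d$. By Proposition \ref{chow}, $\beta$ vanishes on $P'[1/f]$, where $P'$ is a neighborhood of the image of these fibers. Since $\varphi^{-1}(P')=W$, we get $\varphi^{*}\beta=0$. In general we use induction on $b(W)-d$.

After multiplying $P$ by a projective space, we may assume that $W\to\fX\times_{\A^{1}}P$ is a closed immersion. Embed $P$ in $B\times\PP^{N}$ with $N$ large, and put $Q=\fX\times_{\A^{1}}B\times\PP^{N}$. This scheme is regular, and flat over $\fX$ of some relative dimension $d'>d$. By Lemma \ref{reg}, the closed immersion $W\to Q$ is quasi-smooth, of virtual codimension $c=d'-d$. Let $g':W'\to\fX$ be its derived blow-up, with exceptional divisor $E$. Then $g'$ has virtual relative dimension $d'$, and
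\[
b(W')-d'\leq\max(0,\,b(W)-d-1).
\]

We now transport $\beta$ to $W'$. Let $I$ be the fiber of $\OO_{Q}\to\OO_{W}$. For $a\gg0$ there are sections $s_{1},\dots,s_{l}$ of $I(a)$ which generate $\pi_{0}I(a)$. Let $\mathbb{V}$ be the total space of $\OO(a)^{l}$ over $B\times\PP^{N}$, with the subset $\bar{P}\setminus P$ of the zero section removed. Then $P$ is closed in $\mathbb{V}$. The $s_{i}$ give a map of pairs $(Q,W)\to(\mathbb{V},P)$ which is cartesian on classical truncations and surjective on conormal sheaves.

Let $P_{1}$ be the blow-up of $P$ in $\mathbb{V}$, with exceptional divisor $e:E_{1}\to P_{1}$ and projection $q:E_{1}\to P$. It is smooth and quasi-projective over $B$. We obtain a morphism $\varphi_{1}:W'\to P_{1}$ with $\varphi_{1}^{*}E_{1}=E$. The map $W'\to Q\times_{\mathbb{V}}P_{1}$ is a closed immersion, so $W'$ is projective. Put
\[
\beta_{1}=(-[E_{1}])^{c-1}\cdot e_{*}q^{*}\beta .
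\]
This class has excess $>d+c=d'$. The class $(-[E])^{c-1}$ has push-forward $1$ along the $\PP^{c-1}$-bundle $E\to W$. So base change and the projection formula give $g'_{*}\varphi_{1}^{*}\beta_{1}=g_{*}\varphi^{*}\beta$. The left side vanishes by induction.
\end{proof}

\section{Lifting classes to smooth schemes after a blow-up}\label{SL}

Let $\eta_{d}\in\HO^{2d,d}((\PP^{1})^{d})$ be the class of a point.

\begin{thm}\label{lift}
Let $\alpha\in\HO^{i,n}(U)$ come from $\MGL^{i,n}(U)$. Then there are an integer $d\geq0$, a blow-up $b:Z\to\fX\times(\PP^{1})^{d}$ of a nonzero ideal, a smooth quasi-projective scheme $P$ over a base, a morphism $\varphi:Z\to P$ over $\A^{1}$, and a class $\beta\in\HO^{i+2d,n+d}(P[1/f])$ such that
\[
\varphi^{*}\beta=b^{*}(\alpha\cdot\eta_{d})\qquad\text{on }Z[1/f].
\]
\end{thm}

The point is that $\varphi$ is also defined over $f=0$. We represent $\alpha$ by a Nisnevich cocycle of maps to a smooth projective scheme $G$. We then replace these maps by independent variable points of $G$, subject only to the congruences between the original maps.

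\subsection{An unstable representative}
Let $E$ be the tautological bundle of rank $e\geq1$ on a Grassmannian over $\Lambda$. Put $G=\PP(E\oplus\OO)$ and $G'=\PP(E)$, so that $G/G'$ is the Thom space of $E$. Both $G$ and $G'$ are covered by open affine spaces. Let $\mathcal{C}$ be the Nisnevich sheaf of spectra associated with
\[
V\mapsto\operatorname{cofib}\bigl(\Sigma^{\infty}G'(V)_{+}\to\Sigma^{\infty}G(V)_{+}\bigr).
\]
The Thom class is a natural transformation $u:\mathcal{C}\to R\Gamma(-,e)[2e]$. By the definition of $\MGL$ and compactness, we can choose $k$ and $E$, with $e=n+k$, such that $\alpha\cdot\eta_{k}$ comes from the motivic localization of $\mathcal{C}$, evaluated on $U\times(\PP^{1})^{k}$.

We use Morel's formula for this localization \cite[\S4.2]{Mo}. For a sheaf of spectra $\mathcal{F}$, put $\mathcal{F}'(V)=\operatorname{fib}(\mathcal{F}(V\times\A^{1})\to\mathcal{F}(V\times0))$, and let $\Theta\mathcal{F}$ be the cofiber of the evaluation $\mathcal{F}'\to\mathcal{F}$ at $1$. The multiplication of $\A^{1}$ shows that $\mathcal{F}'$ is $\A^{1}$-contractible and that $\mathcal{F}'\to(\Theta\mathcal{F})'$ is null. So the localization is $\varinjlim\Theta^{m}\mathcal{F}$.

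Let $t_{1},\dots,t_{m}$ be the coordinates of $\A^{m}$. A \emph{face} $F\subset\A^{m}$ is defined by setting some of the $t_{l}$ equal to $0$ or $1$. For a scheme $V$ over $\A^{m}$, let $V_{F}$ be the preimage of $F$, and let $\mathcal{F}(V,\partial)$ be the total fiber of the diagram $F\mapsto\mathcal{F}(V_{F})$. Then $\Theta^{m}\mathcal{F}(V)=\mathcal{F}(V\times\A^{m},\partial)[m]$. Hence, for some $m$ and
\[
\cU=U\times(\PP^{1})^{k}\times\A^{m},
\]
there is a class $\tilde{\alpha}$ in $\mathcal{C}(\cU,\partial)$ with
\begin{equation}\label{unst}
u(\tilde{\alpha})=\alpha\cdot\eta_{k}\cdot\gamma,
\end{equation}
where $\gamma$ generates $\HO^{m,0}(\A^{m},\partial)\simeq\Z$.

\subsection{Charts}
Let $L$ be a finite extension of $k(\cU)$, and let $\RZ(L)$ be the space of valuation rings of $L$ containing $A$. It is a spectral space of finite dimension.

Give $B_{0}=\A^{1}\times(\PP^{1})^{m}$, with coordinates $f,t_{1},\dots,t_{m}$, the boundary consisting of the divisors $f=0$ and $t_{l}=0,1,\infty$. Let $\Sigma_{0}$ be its cone complex. Fix $N>e$. The blow-up $\tilde{\PP}$ of the origin in $\PP^{N}$ compactifies $\A^{N}\setminus0$ by two disjoint divisors. For a finite set $S\subset L^{\times}$, put $B_{S}=B_{0}\times\tilde{\PP}^{S}$. Its interior has the canonical $L$-point
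\[
\bigl(f,t_{1},\dots,t_{m},((a,0,\dots,0))_{a\in S}\bigr),
\]
and its cone complex is $\Sigma_{S}=\Sigma_{0}\times\mathbb{R}^{S}$.

A formal Laurent monomial $\mu$ in $f$, $t_{l}$, $1-t_{l}$ and the $a\in S$ gives an element of $L^{\times}$ and a function $\ell_{\mu}$ on $\Sigma_{S}$ which is linear on cones. By a \emph{fan} we mean a subcomplex $\Sigma$ of a regular subdivision of $\Sigma_{S}$. It defines a toroidal scheme $B_{\Sigma}\to B_{S}$, smooth over $\Lambda$ with relative SNC boundary. A cone $\sigma$ \emph{contains} $v\in\RZ(L)$ if $v(\mu)\geq0$ whenever $\ell_{\mu}\geq0$ on $\sigma$. Equivalently, the canonical point extends to an $\OO_{v}$-point of $B_{\sigma}$. Any finite set of inequalities between monomials which holds at $v$ holds on every sufficiently small cone containing $v$.

Fix a projective embedding of $G$. For distinct $y,y'\in G(L)$ with coordinates $(a_{i})$ and $(a'_{i})$, normalized so that the first nonzero entry is $1$, put
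\[
\delta(y,y')=\min\ell_{a_{i}a'_{j}-a_{j}a'_{i}}-\min\ell_{a_{i}}-\min\ell_{a'_{j}}.
\]
Here we omit the terms that are zero in $L$, and we assume that the others lie in $S$. The same formula with $v$ in place of $\ell$ gives the order $\delta_{v}(y,y')$ to which $y$ and $y'$ are congruent in $G(\OO_{v})$. We put $\delta(y,y)=\infty$.

\begin{defi}
A \emph{chart} $\fc=(S,T,\Sigma)$ consists of finite sets $S\subset L^{\times}$ and $T\subset G(L)$ and a fan $\Sigma$ in $\Sigma_{S}$, with the following property. On each cone of $\Sigma$, the functions $\delta(y,y')$ for distinct $y,y'\in T$ are defined, linear, nonnegative and totally ordered, and they satisfy $\delta(y,y'')\geq\min(\delta(y,y'),\delta(y',y''))$.
\end{defi}

Each $\delta(y,y')$ then defines an effective Cartier divisor $D(y,y')$ on $B_{\Sigma}$. Let $P_{\fc}\to B_{\Sigma}$ be universal, among the $B_{\Sigma}$-schemes on which these divisors remain Cartier, for families of morphisms $(\tilde{y})_{y\in T}$ to $G$ such that
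\[
\tilde{y}=\tilde{y}'\text{ on }D(y,y'),\qquad\tilde{y}\text{ factors through }G'\text{ if }y\in G'(L).
\]

\begin{lem}\label{tower}
The scheme $P_{\fc}$ exists. It is smooth over $B_{\Sigma}$ and affine over $B_{\Sigma}\times G^{T}$.
\end{lem}
\begin{proof}
We may assume that $\Sigma$ consists of one cone and its faces. Adjoin the points of $T$ one at a time, those in $G'(L)$ first. For a new point $y$, choose an earlier $y_{0}$ with $\delta(y,y_{0})$ maximal. By the ultrametric inequality, the congruence with $y_{0}$ implies those with all earlier points. So the new stage is the dilatation of the constant family $G$, or $G'$, along the section $\tilde{y}_{0}$ over $D(y,y_{0})$. It is smooth over the previous stage, and over $D(y,y_{0})$ it is a vector bundle.
\end{proof}

The canonical $L$-point of $B_{\Sigma}$ lifts to $P_{\fc}$ by $\tilde{y}=y$, and it extends to $\OO_{v}$ for every $v$ contained in $\Sigma$. We say that $(S',T',\Sigma')$ refines $(S,T,\Sigma)$ if $S\subset S'$, $T\subset T'$, and each cone of $\Sigma'$ projects into a cone of $\Sigma$. A refinement induces a morphism $P_{\fc'}\to P_{\fc}$, and the same holds for extensions of $L$.

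The conditions in the definition hold at each valuation. So the charts containing a given quasi-compact open $\cV\subset\RZ(L)$ form a directed set, in which $S$ and $T$ become arbitrarily large. For a face $F$, define
\[
\cE_{F}(\cV)=\varinjlim_{\fc\supset\cV}R\Gamma\bigl((P_{\fc})_{F},e\bigr).
\]

\begin{lem}\label{zar}
$\cE_{F}$ is a sheaf on $\RZ(L)$.
\end{lem}
\begin{proof}
Let $\mathrm{Val}$ be the inverse limit of the finite sets of cones of all subdivisions of all $\Sigma_{S}$. It is a spectral space whose quasi-compact opens are given by fans. Its points are total preorders on the group of monomials, and generization is passage to the quotient by a convex subgroup. Every element of $L^{\times}$ is a monomial. Hence $\RZ(L)$ is a subspace of $\mathrm{Val}$ stable under generization.

A quasi-compact subset stable under generization is the intersection of its quasi-compact open neighborhoods. So compactness of the constructible topology gives the following for two such subsets $\cV_{1},\cV_{2}$:
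\begin{equation}\label{cpt}
\begin{gathered}
\text{every neighborhood of $\cV_{1}\cap\cV_{2}$ contains $O_{1}\cap O_{2}$}\\
\text{for some quasi-compact opens $O_{i}\supset\cV_{i}$.}
\end{gathered}
\end{equation}
Thus the Mayer--Vietoris square of $\cE_{F}$ for $\cV_{1}\cup\cV_{2}$ is a filtered colimit of Mayer--Vietoris squares of open covers of the schemes $(P_{\fc})_{F}$.
\end{proof}

\subsection{Nisnevich descent}
For a connected separated \'{e}tale $\cU$-scheme $V$ of finite type, let $\RZ(V)\subset\RZ(k(V))$ be the set of valuations with center on $V$, and put $\cE_{F}(V)=\cE_{F}(\RZ(V))$. For general $V$ take the product over the components. By flattening \cite{RG}, $\RZ(V)=\varprojlim V\times_{\cU}\cU'$, where $\cU'$ runs through the blow-ups of $\cU$.

\begin{prop}\label{nis}
$\cE_{F}$ is a sheaf on the small Nisnevich site of $\cU$.
\end{prop}
\begin{proof}
Let $V_{1}\to V$ be \'{e}tale and an isomorphism over a closed subscheme $Z\subset V$. We must compare the sections with support in $Z$. We may assume that $V$ is connected and $Z\neq V$. The preimages of $Z$ in $\RZ(V_{1})$ and $\RZ(V)$ are homeomorphic. By Lemma \ref{zar} and \cite[Theorem 3.12]{CM}, it suffices to compare the stalks of the two sheaves of sections with support.

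So let $v$ be a valuation of $L=k(V)$ centered on $Z$, and let $v_{1}$ be the corresponding valuation of a function field $L_{1}$ of $V_{1}$. Let $h\in\OO_{v}$ generate the ideal of $Z$. Then $v$ and $v_{1}$ have the same value group, and $\OO_{v}/h=\OO_{v_{1}}/h$. The stalk at $v$ is
\begin{equation}\label{stalk}
\varinjlim_{\fc}R\Gamma_{D(h)}\bigl((P_{\fc})_{F},e\bigr).
\end{equation}
Here $\fc=(S,T,\sigma)$ runs through the charts given by one cone containing $v$, with $h\in S$ and $\ell_{h}\geq0$ on $\sigma$, and $D(h)$ is the divisor of $\ell_{h}$. Indeed, a monomial $\mu$ lies in $\OO_{v}[1/h]$ if and only if $\mu h^{j}\in\OO_{v}$ for some $j$. So the faces $\sigma\cap\{\ell_{h}=0\}$ are cofinal among the cones containing the valuation ring $\OO_{v}[1/h]$.

We construct arbitrarily fine pairs of charts $\fc$ for $v$ and $\fc_{1}$ for $v_{1}$, with $\fc_{1}$ refining $\fc$, for which the terms of (\ref{stalk}) agree.

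Start with any finite $T_{1}\subset G(L_{1})$. Since $G$ and $G'$ are covered by affine spaces, their points over quotients of $\OO_{v}$ lift to $\OO_{v}$. So we can add points of $G(L)$ to $T_{1}$ until $T=T_{1}\cap G(L)$ has these properties:
\begin{itemize}
\item[(i)] each $y\in T_{1}$ is congruent modulo $h$ to a point of $T$;
\item[(ii)] for each $y\in T$, the maximum of $\delta_{v_{1}}(y,y')$ over $y'\in G'(L_{1})$ is attained at a point of $T\cap G'(L)$.
\end{itemize}
Next take $S_{1}\subset L_{1}^{\times}$ large, such that $S=S_{1}\cap L$ contains, for each $a\in S_{1}\setminus S$, an element $a^{\flat}$ with $v(a^{\flat})=v_{1}(a)$. Take a small regular cone $\sigma$ in $\Sigma_{S}$ containing $v$. Let $\sigma_{1}$ be its lift to $\Sigma_{S_{1}}$ defined by $\ell_{a}=\ell_{a^{\flat}}$. This is a regular cone containing $v_{1}$, and it becomes arbitrarily small with $\sigma$. Put $\fc=(S,T,\sigma)$ and $\fc_{1}=(S_{1},T_{1},\sigma_{1})$, and factor
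\[
P_{\fc_{1}}\to P_{\fc}\times_{B_{\sigma}}B_{\sigma_{1}}\to P_{\fc}.
\]

The second map is a composite of complements of zero sections in vector bundles of rank $N$. Since $N>e$, it does not change cohomology of weight $e$, with or without supports, after any base change.

For the first map, adjoin the points of $T_{1}\setminus T$ as in Lemma \ref{tower}, those in $G'(L_{1})$ first. By (ii) and the ultrametric inequality, a nearest earlier point $y_{0}$ to a point $y\in G'(L_{1})$ can be chosen in $G'$. By (i), $\delta(y,y_{0})\geq\ell_{h}$ for every new $y$, if $\sigma$ is small. So the first map is smooth, and over $D(h)$ it is a tower of vector bundles. By smooth base change and homotopy invariance, it does not change cohomology with support in $D(h)$, also after restriction to $F$.
\end{proof}

\subsection{Proof of Theorem \ref{lift}}
\emph{Step 1: mapping the cocycle to $\cE$.} For $V$ connected and \'{e}tale over $\cU$, let $G(V)_{F}$ be the image of $G(V)$ in $G(V_{F})$, and define $G'(V)_{F}$ in the same way. Since $G$ and $G'$ are smooth, $V\mapsto\mathcal{C}(V_{F})$ is the Nisnevich sheaf associated with the cofiber of $\Sigma^{\infty}(G'(V)_{F})_{+}\to\Sigma^{\infty}(G(V)_{F})_{+}$.

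Each $y\in G(V)$ gives a morphism $\tilde{y}:P_{\fc}\to G$ for all fine charts $\fc\supset\RZ(V)$. Let $F$ be defined by equations $\tau_{j}\in\{t_{l},1-t_{l}\}$. If $y=y'$ on $V_{F}$, then $\delta_{v}(y,y')\geq\min_{j}v(\tau_{j})$ on $\RZ(V)$. The same inequality holds on fine charts, so $\tilde{y}=\tilde{y}'$ on $(P_{\fc})_{F}$. We obtain maps of sets
\[
G(V)_{F}\to\varinjlim_{\fc}\operatorname{Hom}\bigl((P_{\fc})_{F},G\bigr),
\]
natural in $V$ and $F$ and compatible with $G'$. Compose them with $u$. By Proposition \ref{nis}, this gives the first of the maps of sheaves
\begin{equation}\label{fact}
\mathcal{C}(V_{F})\to\cE_{F}(V)[2e]\to\varinjlim_{\cU'}R\Gamma\bigl((V\times_{\cU}\cU')_{F},e\bigr)[2e].
\end{equation}
The second map is induced by the canonical point of $P_{\fc}$, which extends to $V\times_{\cU}\cU'$ for large $\cU'$. Both maps are natural in $F$. Since $\tilde{y}$ pulls back to $y$, the composite is $u$ followed by pull-back to $\cU'$. This holds on the presheaf, and hence on the associated sheaf.

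\emph{Step 2: choosing $P$.} Take $V=\cU$ and total fibers in (\ref{fact}). The class $\tilde{\alpha}$ gives a class on a chart containing $\RZ(\cU)$. The set $\RZ(\cU)$ is cut out in $\RZ(k(\cU))$ by $v(f)=0$ and $v(t_{l})\geq0$. By (\ref{cpt}), there is a chart $\fc=(S,T,\Sigma)$ containing all of $\RZ(k(\cU))$ such that our class is represented by a class $\beta_{0}$ on $(P^{\circ},\partial)$. Here $P=P_{\fc}$, and $P^{\circ}\subset P[1/f]$ is the preimage of $\A^{m}$.

After a refinement, $\Sigma$ lies in a projective regular subdivision of $\Sigma_{S}$. The toroidal scheme of this subdivision is a base, and $P$ is smooth and quasi-projective over it. Put $d=k+m$. The canonical point of $P$ extends to every valuation ring containing $A$. So it extends to a morphism $\varphi:Z\to P$ from a blow-up $Z$ of $\fX\times(\PP^{1})^{d}$. By (\ref{unst}) and Step 1, for $Z$ large,
\begin{equation}\label{almost}
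\varphi^{*}\beta_{0}=b^{*}(\alpha\cdot\eta_{k}\cdot\gamma).
\end{equation}

\emph{Step 3: removing the faces.} The unit $(t_{l}-1)/t_{l}$ on $\PP^{1}\setminus\{0,1\}$ equals $1$ at $\infty$. The product of these $m$ units is a class $\theta$ of bidegree $(m,m)$ on $(\PP^{1}\setminus\{0,1\})^{m}$, relative to the divisors $t_{l}=\infty$.

Let $V$ be any scheme over $(\PP^{1})^{m}$, and $V^{\circ}$ the preimage of $\A^{m}$. A class on $(V^{\circ},\partial)$ is a section of a motivic sheaf on $V$ which vanishes along $t_{l}=0,1$. The pull-back of $\theta$ is a section of one which vanishes along $t_{l}=\infty$. Their tensor product is the extension by zero of the constant sheaf from the complement of all these divisors. So multiplication by $\theta$ is a map $\HO^{a,e}(V^{\circ},\partial)\to\HO^{a+m,e+m}(V)$, natural in $V$. For $V=(\PP^{1})^{m}$ it sends $\gamma$ to $\pm\eta_{m}$, by Poincar\'{e} duality for $\PP^{1}\setminus\{0,1\}\simeq\mathbb{G}_{m}$. By (\ref{almost}), the class $\beta=\pm\beta_{0}\cdot\theta$ on $P[1/f]$ has the required property. \qed

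\section{The vanishing above the weight}\label{SV}

\begin{thm}\label{open}
$\HO^{i,n}(U)=0$ for $i>n$.
\end{thm}
\begin{proof}
If $\kappa$ is finite, pass to infinite unramified towers of $\ell$-power degree over $\Lambda$, for two primes $\ell$, and use transfers. So we may assume that $\kappa$ is infinite.

The excess of a nonzero class on $U$ is at most $\dim U$. Suppose that $\alpha$ is a nonzero class of maximal excess $\varepsilon>0$. By Corollary \ref{top} it comes from $\MGL$. Take $d$, $Z$, $P$, $\varphi$, $\beta$ as in Theorem \ref{lift}. The scheme $Z$ is a localization of an integral projective flat $\Lambda$-scheme. So Theorem \ref{QS} gives a projective morphism $W\to Z$ which is an isomorphism over a dense open subset, with $W$ essentially quasi-smooth over $\Lambda$. We may assume $W$ connected.

By Lemma \ref{reg}, $W\to\fX\times(\PP^{1})^{d}$ is quasi-smooth, of virtual relative dimension $0$. The push-forward of $1$ lies in $\HO^{0,0}=\Z$, and it equals $1$ by restriction to a dense open subset. Let $g:W\to\fX$ be the structure map. The projection formula gives $g_{*}(\beta|_{W})=\alpha$. But $\beta$ has excess $\varepsilon+d>d$, so $\alpha=0$ by Proposition \ref{KV}.
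\end{proof}

\begin{thm}\label{main}
Let $R$ be a regular ring essentially of finite type over $\Lambda$. Suppose that $R$ is local, or semilocal with all residue characteristics equal to $p$. Then $\HO^{i}_{\Zar}(R,\Z(n))=0$ for $i>n$.
\end{thm}
\begin{proof}
If $R$ is local of residue characteristic $0$, it is essentially smooth over a field and the result is classical. Otherwise we may assume that $R$ is a domain. A given class is defined on a connected regular affine model $X$ of $R$. After specializing the closed points of $\spec R$ inside $X$, we may assume that they are closed points $x_{j}$ of $X_{\kappa}$.

Let $d=\dim X$ and embed $X$ in $\A^{M}$. At $x_{j}$, its ideal is generated by $M+1-d$ members of a regular system of parameters. Since $\kappa$ is perfect, the kernel of $\mathfrak{m}_{x_{j}}/\mathfrak{m}_{x_{j}}^{2}\to\Omega^{1}_{\A^{M}/\Lambda}\otimes\kappa(x_{j})$ is spanned by $\pi$. So the ideal contains $M-d$ elements whose differentials are independent at all $x_{j}$. They cut out a scheme which is smooth at the $x_{j}$ and contains $X$ as a divisor. Thus $R=A/(f)$ as in the Notations. In the exact sequence
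\[
\HO^{i+1,n+1}(A[1/f])\to\HO^{i}_{\Zar}(R,\Z(n))\to\HO^{i+2,n+1}(A),
\]
the outer terms vanish for $i>n$, by Theorem \ref{open} applied to $f$ and to $1$.
\end{proof}

\begin{cor}\label{BL}
The assertions of Corollary \ref{IntBL} hold.
\end{cor}
\begin{proof}
Assertions (a) and (b) are known with $\tau_{\leq n+1}$ applied to the cycle complex (\cite[\S1 and Proposition 1.9]{Sak3}). By Theorem \ref{main} the truncation is unnecessary.

For (c), the equicharacteristic case is known \cite{CHK}. So let $\iota:Y\to\spec R$ be the divisor $\pi=0$, and let $\mathcal{K}$ be the cone of $\Z/p^{r}(n)\to R\epsilon_{*}\Z/p^{r}(n)_{\et}$. By localization, $R\iota^{!}\mathcal{K}$ is the cone of the composite
\[
\Z/p^{r}(n-1)_{Y}[-2]\to R\epsilon_{*}\Z/p^{r}(n-1)_{Y,\et}[-2]\to R\epsilon_{*}R\iota^{!}\Z/p^{r}(n)_{\et}.
\]
The cone of the first map lies in degrees $\geq n+2$: filter by codimension and apply \cite{GL} to the residue fields of $Y$. So does the cone of the second map, by the Beilinson--Lichtenbaum theorem \cite{V} on the generic fibers of the strict henselizations.

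Hence $\HO^{n+1}(R,\mathcal{K})$ injects into $\HO^{n+1}(R[1/p],\mathcal{K})=\HO^{0}(R[1/p],R^{n+1}\epsilon_{*}\mu_{p^{r}}^{\otimes n})$. By the Bloch--Ogus theorem, this group injects into the cohomology of $k(R)$. Finally, $\HO^{n+1}_{\et}(R,\Z/p^{r}(n))$ injects into $\HO^{n+1}(R,\mathcal{K})$ by Theorem \ref{main}.
\end{proof}

\section{The Gersten-type conjecture}\label{SG}

In this section $R$ is a regular semilocal ring, essentially of finite type and flat over $\Lambda$, with $\pi$ in its Jacobson radical. We assume $\pi=ut_{1}^{e_{1}}\cdots t_{r}^{e_{r}}$, where $u$ is a unit and the $t_{i}$ define the components of an SNC divisor. Put $X=\spec R$, and let $\iota:Y\to X$ and $j:X_{\eta}\to X$ be the reduced closed fiber and the generic fiber.

\begin{lem}\label{gen}
For $i>n$ we have $\HO^{i,n}(X_{\eta})=0$ and $\HO^{i}_{\Zar}(Y,\Z(n))=0$.
\end{lem}
\begin{proof}
Remove the components of $Y$ one at a time. The localization sequence and induction on $r$ reduce the first assertion to Theorem \ref{main} for $X$ and for the intersections of components of $Y$. The second follows from the first by localization.
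\end{proof}

We use two finite flat covers of degree prime to $p$. For the first, adjoin $(p-1)$-st roots of the $t_{i}$, and normalize in the tensor product with $\mathbb{Q}(\mu_{p})$. The normalization is \'{e}tale by Abhyankar's lemma. So the cover is of the same type as $R$ and contains $\mu_{p}$.

For the second, suppose that the $e_{i}$ are prime to $p$, and put $m=(p-1)e_{1}\cdots e_{r}$. Adjoin an $(m/e_{i})$-th root of each $t_{i}$ and an $m$-th root of $u$, and then $\mu_{p}$ as before. This cover contains $\mu_{p}$ and is strictly semistable over $\Lambda[\pi^{1/m}]$.

\begin{thm}\label{SNC}
The Gersten complexes for $\HO^{q}_{\et}(X_{\eta},\mu_{p}^{\otimes n})$ and $\HO^{q}_{\Zar}(X,\Z/p(n))$ are exact. If $p$ is odd, so is the Gersten complex for $K_{q}(X;\Z/p)$.
\end{thm}
\begin{proof}
For the first complex we may assume $\mu_{p}\subset R$, by a transfer argument. We argue as in \cite[Proposition 1.6]{Sak3}. By \cite{V} there are triangles
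\[
\Z/p(q-1)\to\Z/p(q)\to R^{q}\epsilon_{*}\Z/p\,[-q]
\]
on $X_{\eta}$. So Lemma \ref{gen} gives $\HO^{s}_{\Zar}(X_{\eta},R^{q}\epsilon_{*}\Z/p)=0$ for $s>0$. By the Bloch--Ogus theorem, these groups are the cohomology of the Gersten complex. The coniveau spectral sequence then identifies the cohomology in degree $0$.

The second complex is zero for $q>n$. By \cite{GL}, the points of $Y$ contribute to it only for $q=n$. So for $q<n$ it is the first complex. For $q=n$, it is an extension of the first complex by the shifted Gersten complex of $K^{M}_{n-1}/p$ on $Y$. The latter has cohomology $\HO^{n-1+s}_{\Zar}(Y,\Z/p(n-1))$, which vanishes for $s>0$. The result follows from the sequence
\begin{equation}\label{res}
0\to\HO^{n}_{\Zar}(X,\Z/p(n))\to\HO^{n}_{\et}(X_{\eta},\mu_{p}^{\otimes n})\to\HO^{n-1}_{\Zar}(Y,\Z/p(n-1))\to0,
\end{equation}
which is exact by Theorem \ref{main}.

For odd $p$, the mod $p$ motivic spectral sequence of a field degenerates. In characteristic $p$ this is \cite{GL}. In characteristic $0$ one may adjoin $\mu_{p}$, and then the $E_{2}$-term is generated by units and the Bott element. The spectral sequence is compatible with localization \cite{Le}. So the third complex has a finite filtration whose graded pieces are complexes of the second kind. It is therefore exact in positive degrees, and Quillen's spectral sequence identifies its cohomology in degree $0$.
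\end{proof}

Until Theorem \ref{GT}, suppose that $X$ is strictly semistable, $\mu_{p}\subset R$, and $\kappa$ is infinite. We use the notation of \S\ref{VC} and omit Tate twists on $X_{\eta}$. Recall that an affine noetherian $\mathbb{F}_{p}$-scheme has $p$-cohomological dimension $\leq1$.

\begin{lem}\label{symb}
Let $Z$ be a semilocal scheme of an SNC variety over $\kappa$, and $q\geq1$. Then $\HO^{0}(Z,\lambda^{q}_{Z})$ is generated by the forms $d\log y_{1}\wedge\dots\wedge d\log y_{q}$ with $y_{i}\in\OO(Z)^{\times}$.
\end{lem}
\begin{proof}
Write $Z$ as an SNC divisor $t=0$ in an essentially smooth semilocal $\kappa$-scheme. Let $B$ be the $t$-adic completion of the ring of that scheme. A section of $\lambda^{q}_{Z}$ is a compatible family of forms on the components of $Z$. It lifts to some $\omega\in\Omega^{q}_{B}$, unique modulo $t\Omega^{q}_{B}(\log Z)$.

The class $(C^{-1}-1)\omega\in\Omega^{q}_{B}/d\Omega_{B}^{q-1}$ is represented by a form $\omega_{0}\in t\Omega^{q}_{B}(\log Z)$, as this holds \'{e}tale locally. Choose successively $\omega_{a+1}\in t^{p^{a+1}}\Omega^{q}_{B}(\log Z)$ representing $C^{-1}\omega_{a}$. Then $\omega+\sum_{a}\omega_{a}$ is a lift fixed by $C^{-1}$, so it lies in $\HO^{0}(B,\Omega^{q}_{\log})$. This group is generated by symbols, by \cite{BK} and the Gersten conjecture for Milnor $K$-theory of regular semilocal rings containing an infinite field \cite{Ke}.
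\end{proof}

Call a Zariski sheaf $\mathcal{G}$ on an equidimensional semilocal scheme \emph{good} if it has no higher cohomology and $\HO^{s}_{x}(\mathcal{G})=0$ for $s\neq\operatorname{codim}x$. Good sheaves are stable under extension. Call a bounded below \'{e}tale complex $\mathcal{K}$ good if all $R^{a}\epsilon_{*}\mathcal{K}$ are good. This is equivalent to the exactness of the augmented Cousin complexes of $\mathcal{K}$, on the scheme and on all its local rings.

\begin{lem}\label{good}
The \'{e}tale sheaves $\nu^{q}_{Y}$ $(q\geq0)$ and $M^{q}$ $(q\geq1)$ are good.
\end{lem}
\begin{proof}
By purity \cite[Theorem 2.4.2]{SaL} and the bound on cohomological dimension, the coniveau spectral sequence of $\nu^{q}_{Y}$ has two rows. The bottom row is the Gersten complex of $K^{M}_{q}/p$, which is exact by Lemma \ref{gen}. The abutment vanishes in degrees $\geq2$, so the top row is exact too. The same applies to the local rings of $Y$.

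Next, $\lambda^{q}_{Z}$ is good for $Z$ and $q$ as in Lemma \ref{symb}. For smooth $Z$ see \cite{CHK}. In general write $Z=Z'\cup Z''$, where $Z''$ is one component and $Z'$ is the union of the others. There is an exact sequence (\cite[\S3.2]{SaL})
\[
0\to\lambda^{q}_{Z}\to\lambda^{q}_{Z'}\oplus\lambda^{q}_{Z''}\to\lambda^{q}_{Z'\cap Z''}\to0 .
\]
On semilocal schemes, the last map is surjective on $\HO^{0}$ by Lemma \ref{symb}, and on $\HO^{1}$ by the bound on cohomological dimension. So each $R^{a}\epsilon_{*}$ keeps the sequence exact. Since $Z'\cap Z''$ has codimension one, the assertion follows by induction on the number of components.

The sheaves $\omega^{a}_{Y}$ are maximal Cohen--Macaulay modules, also when $\OO_{Y}$ acts through Frobenius. By the Cartier isomorphism and descending induction on $a$, so are $\mathcal{Z}^{a}$ and $\mathcal{B}^{a}$. So are $\omega_{Y}^{a}/\mathcal{Z}^{a}\simeq\mathcal{B}^{a+1}$ and $\omega^{a}_{Y}/\mathcal{B}^{a}$, which is an extension of $\mathcal{B}^{a+1}$ by $\omega^{a}_{Y}$. Hence $U^{1}M^{q}$ is good and has no $\HO^{1}$ on affine schemes, by (V2).

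The quotient maps in (V1) are surjective on sections over semilocal schemes, by this vanishing and by (\ref{res}). So $R^{a}\epsilon_{*}$ preserves these extensions, and $M^{q}$ is good.
\end{proof}

\begin{lem}\label{surj}
The map $\HO^{a}_{\et}(X_{\eta},\Z/p)\to\HO^{a}_{\et}(Y,\iota^{*}Rj_{*}\Z/p)$ is surjective for all $a$.
\end{lem}
\begin{proof}
We follow the smooth case in \cite[\S\S4--5]{Sak2}; in degree $0$ we may assume $a\geq1$ or $Y$ connected, and only $a\geq1$ is used below. The target is an extension of $\HO^{0}(Y,M^{a})$ by $\HO^{1}(Y,M^{a-1})$. The source maps onto $\HO^{0}(Y,M^{a})$ by (V1), (V2), (\ref{res}) and Lemma \ref{symb}.

By (V2), (V3) and Artin--Schreier theory, $\HO^{1}(Y,M^{a-1})$ is generated by products of a class in $\HO^{1}(Y,\Z/p)$ and a symbol of units of $X_{\eta}$. A class in $\HO^{1}(Y,\Z/p)$ is given by an equation $T^{p}-T=\bar{x}$ with $x\in R$. Let $\zeta$ be a primitive $p$-th root of unity. Then $((1+(\zeta-1)T)^{p}-1)/(\zeta-1)^{p}=x$ defines a $\Z/p$-torsor over $X$ which lifts the class.
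\end{proof}

\begin{thm}\label{GT}
Let $R$ be as at the beginning of this section, with all $e_{i}$ prime to $p$. Then (\ref{Cous}) is exact for all $q$ and all $n\geq0$.
\end{thm}
\begin{proof}
The complex (\ref{Cous}) is a direct summand of the corresponding complex for a regular finite flat cover of degree prime to $p$. Use the second cover above and, if $\kappa$ is finite, an infinite unramified tower of degree prime to $p$. So we may assume that $X$ is strictly semistable, $\mu_{p}\subset R$, and $\kappa$ is infinite. By Corollary \ref{BL}, $\Z/p(n)_{\et}$ is $\fT=\fT_{1}(n)$.

By (V4), the cohomology sheaves of $\mathcal{K}=R\iota^{!}\fT$ are $\nu_{Y}^{n-1}$ in degree $n+1$, and $M^{a}$ in degree $a+1$ for $a>n$. Each $R^{a}\epsilon_{*}\mathcal{K}$ is an extension of $\epsilon_{*}\mathcal{H}^{a}(\mathcal{K})$ by $R^{1}\epsilon_{*}\mathcal{H}^{a-1}(\mathcal{K})$. So $\mathcal{K}$ is good by Lemma \ref{good}.

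Consider (\ref{Cous}) without its first term. The points of $Y$ give a subcomplex. Since $\mathcal{K}$ is good, its only cohomology is $\HO^{q+1}_{Y}(X,\fT)$, in degree $1$. By Theorem \ref{SNC}, the only cohomology of the quotient is $\HO^{q}_{\et}(X_{\eta},\Z/p)$, in degree $0$. By the localization sequence, it remains to show that
\begin{equation}\label{inj}
\HO^{q}_{\et}(X,\fT)\to\HO^{q}_{\et}(X_{\eta},\Z/p)
\end{equation}
is injective for every $q$.

For $q\leq n$ this holds because $\mathcal{K}$ lies in degrees $>n$. For $q=n+1$ it follows from (\ref{res}), since $\HO^{n+1}_{Y}(X,\fT)=\HO^{0}(Y,\nu_{Y}^{n-1})$. Let $q\geq n+2$. Then $\HO^{q}(Y,\iota^{*}\fT)=0$, so $\HO^{q}(X,j_{!}\Z/p)\to\HO^{q}(X,\fT)$ is surjective. Its composite with (\ref{inj}) is injective, by Lemma \ref{surj} for $a=q-1\geq1$ and the triangle $j_{!}\to Rj_{*}\to\iota_{*}\iota^{*}Rj_{*}$. Hence (\ref{inj}) is injective.
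\end{proof}

\end{document}
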